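\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bv}{\mathbf v}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Poisson statistics beyond pair correlation]{Explicit integrable systems with Poisson statistics beyond pair correlation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Berry--Tabor conjecture for correlations of order three and higher in explicit examples. For each $k$ and each $d\ge 2k^2$, we give positive definite inhomogeneous quadratic forms in $d$ variables, with algebraic coefficients, whose values at integer points have Poisson correlations of all orders up to $k$. These values are the eigenvalues, all simple, of a flat torus with Aharonov--Bohm fluxes. The main ingredient is a moment bound at the critical exponent for a Margulis function on integer matrices, which we transfer to a sparse set of matrices by Schmidt's theorem.

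We also write down a separable Schr\"odinger operator on a three-dimensional waveguide whose unfolded spectrum converges locally to a Poisson process. In particular, its level spacing distribution is exponential.
\end{abstract}

\maketitle

\section{Introduction}

The Berry--Tabor conjecture \cite{BT77} predicts that the high eigenvalues of a generic quantum system with integrable classical limit behave locally like a Poisson process. To formulate it, one unfolds the spectrum by Weyl's law into a sequence $\xi_1\le\xi_2\le\cdots$ with $\xi_i\sim i$. We say that the \emph{$k$-point correlation is Poisson} if for every $g\in C_c(\R^{k-1})$
\[
\lim_{N\to\infty}\frac1N\sum_{\substack{i_0,\dots,i_{k-1}\text{ distinct}\\ i_0\le N}}
g(\xi_{i_1}-\xi_{i_0},\dots,\xi_{i_{k-1}}-\xi_{i_0})=\int_{\R^{k-1}}g .
\]

The eigenvalues of a flat torus are the values of a quadratic form, and the case $k=2$ is a version of the quantitative Oppenheim conjecture. It was proved under explicit Diophantine conditions by Eskin, Margulis, and Mozes \cite{EMM05} in dimension two, by Marklof \cite{Mar02,Mar03} for cubic tori with flux, and by Kim, Marklof, and Welsh \cite{KMW26} for three-dimensional boxes. For $k\ge3$ one has to count the solutions of $k-1$ simultaneous quadratic inequalities. We know of no explicit Laplace or Schr\"odinger operator for which the triple correlation has been shown to be Poisson, and it is noted in \cite{KMW26} that the full conjecture has not been proved for a single example. In this paper we give examples of both kinds.

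Let $b\ge2$. For $1\le j\le b$ let $Q_j$ be a positive definite quadratic form with integer coefficients in $d_j$ variables, and let $\lambda_j>0$ and $a^j\in\R^{d_j}$. Put $d=d_1+\dots+d_b$ and $a=(a^1,\dots,a^b)$. For $m=(m^1,\dots,m^b)\in\R^d$ let
\[
Q(m)=\sum_{j=1}^b\lambda_jQ_j(m^j),\qquad E(m)=Q(m-a).
\]
The numbers $E(m)$, $m\in\Z^d$, form the spectrum of a product of $b$ flat tori with flux $a$. The unfolded eigenvalues are $\xi(m)=c_QE(m)^{d/2}$, where $c_Q=\operatorname{Vol}\{Q\le1\}$.

\begin{defi}
A vector $\omega\in\R^n$ is \emph{strongly Diophantine} if for every $\eps>0$ there is $c>0$ such that
\begin{equation}\label{eq:dio}
|\omega\cdot u|\ge c\prod_{i\ne i_0}\max(1,|u_i|)^{-1-\eps}
\end{equation}
for every nonzero $u\in\Z^n$ and every index $i_0$.
\end{defi}

Almost every $\omega$ is strongly Diophantine, by the Borel--Cantelli lemma. By a theorem of Schmidt \cite{Sch70}, so is every $\omega$ whose entries are algebraic and linearly independent over $\mathbb Q$. Our first main result is the following.

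\begin{thm}[Higher correlations]\label{thm:main}
Suppose that $d_j\ge2b$ for all $j$, and that
\[
\omega=(\lambda_1,\dots,\lambda_b,\lambda_1a^1,\dots,\lambda_ba^b)\in\R^{b+d}
\]
is strongly Diophantine. Then the eigenvalues $E(m)$ are simple, and their $k$-point correlation is Poisson for every $2\le k\le b$.
\end{thm}

For instance, with $\mathsf a=(\sqrt5,\sqrt7,\sqrt{11},\sqrt{13},\sqrt{17},\sqrt{19})$, the numbers
\[
|m^1-\mathsf a|^2+\sqrt2\,|m^2-\mathsf a|^2+\sqrt3\,|m^3-\mathsf a|^2,\qquad m^1,m^2,m^3\in\Z^6,
\]
have Poisson pair and triple correlations.

\begin{cor}[Gaps]\label{cor:gaps}
Under the assumptions of Theorem~\ref{thm:main}, for every $s>0$,
\[
\limsup_{N\to\infty}\Big|\frac1N\#\{i\le N:\xi_{i+1}-\xi_i>s\}-e^{-s}\Big|\le\frac{s^{b-1}}{(b-1)!}.
\]
\end{cor}

We deduce Theorem~\ref{thm:main} from a quantitative Oppenheim theorem for a system of inequalities in shrinking intervals. For $F\in C_c^\infty((\R^d\setminus\{0\})^{r+1}\times\R^r)$ let
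\[
\cN_T(F)=\sum_{\substack{m_0,\dots,m_r\in\Z^d\\ \text{distinct}}}
F\Big(\frac{m_0}T,\dots,\frac{m_r}T,\big(T^{d-2}(E(m_i)-E(m_0))\big)_{1\le i\le r}\Big),
\]
\[
J_F(z_0)=\int_{\R^r}\int_{\{Q=Q(z_0)\}^r}F(z_0,\dots,z_r,s)\prod_{i=1}^r\frac{d\sigma(z_i)}{|\nabla Q(z_i)|}\,ds,
\]
where $d\sigma$ denotes surface measure.

\begin{thm}[Count at the scale of the mean spacing]\label{thm:count}
Under the assumptions of Theorem~\ref{thm:main}, there is $\delta=\delta(b,d)>0$ such that for $1\le r<b$
\[
\cN_T(F)=T^d\int_{\R^d}J_F(z)\,dz+O(T^{d-\delta}).
\]
\end{thm}

Our second main result gives the full Poisson law for one operator. Let
\[
U(x)=\begin{cases}45(1-x^2)^2-\log^4|x|&\text{if }0<|x|<1,\\0&\text{otherwise},\end{cases}
\qquad V(x)=U(x-1)+U(x+1).
\]
The constant $45$ is chosen so that $\int U=0$.

\begin{thm}[Complete Poisson statistics]\label{thm:guide}
Let $\Lambda_1\le\Lambda_2\le\cdots$ be the eigenvalues of
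\[
-\Delta+x_1^2+V(x_1)\qquad\text{on}\qquad \R\times(0,2^{-1/4}\pi)\times(0,3^{-1/4}\pi)
\]
with Dirichlet boundary conditions, and let $\xi_i=\pi\Lambda_i^2/(16\cdot6^{1/4})$. Let $I$ be a finite union of bounded intervals and let $t$ be uniformly distributed in $[0,N]$. As $N\to\infty$, the random variable $\#\{i:\xi_i\in t+I\}$ converges in law to a Poisson variable of mean $|I|$. Moreover, for every $s>0$,
\[
\lim_{N\to\infty}\frac1N\#\{i\le N:\xi_{i+1}-\xi_i>s\}=e^{-s}.
\]
\end{thm}

\begin{remark}
In Theorem~\ref{thm:main} the dimension grows with $k$, and the flux is essential to the proof. We do not obtain the full Poisson law for any one torus, nor any result for tori without flux.

The system in Theorem~\ref{thm:guide} is separable. Without $V$ it is a boxed oscillator, whose energy surfaces in action variables are paraboloids and so have the nonzero curvature required in \cite{BT77}. The potential $V$ is specially chosen: it moves a typical level $\Lambda$ by about $(\log\Lambda)^3$ mean spacings. Our proof does not apply to $V=0$.
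\end{remark}

\subsection{Moments of Margulis functions}
In \cite{EMM98,EMM05}, and in Kim's work \cite{Kim24} on forms of signature $(2,1)$, the central estimate is a moment bound for a Margulis function along a unipotent orbit. In \cite{Kim24} the locus where the natural estimate fails is isolated and then controlled by a separate avoidance argument. We follow this plan, but we average over a sparse set of integer matrices and use no unipotent flow.

Let $1\le r<b$ and $D=2b$. For a rational subspace $W\subseteq\R^D$ let $H(W)$ be the covolume of $W\cap\Z^D$ in $W$, with $H(\{0\})=1$. Let $T$ be large, let $0<\eps<\eta$ be small, and put $M=T^{1-\eps}$. For an integer $r\times D$ matrix $X$ define
\begin{equation}\label{eq:alpha}
\alpha(X)=\max\big\{M^{-\dim W}H(W)^{-1}:\ W\text{ is rational and contains the rows of }X\big\}.
\end{equation}

\begin{defi}
The matrix $X$ is \emph{tame} if every $W$ attaining the maximum in \eqref{eq:alpha} satisfies $H(W)\ge T^{\dim W-\eta}$. Otherwise $X$ is \emph{wild}.
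\end{defi}

\begin{thm}[Moment estimate]\label{thm:moment}
For every fixed $C\ge1$,
\[
\sum_{\|X\|\le CT}\alpha(X)^b\ll T^{\eps bD},\qquad
\sum_{\substack{\|X\|\le CT\\ X\text{ wild}}}\alpha(X)^b\ll T^{\eps bD-\eta}.
\]
\end{thm}

There are about $T^{2br}$ matrices in the first sum, and $\alpha$ is typically about $T^{-2r}$. The zero matrix has $\alpha=1$, so it contributes as much as all typical matrices together. Thus the exponent $b$ is critical. It is also exactly the exponent that our application requires.

\subsection{Related results}
Sarnak \cite{Sar97} proved that almost every two-dimensional flat torus has Poisson pair correlation. Further deterministic results on pair correlation are in \cite{MM11,LMW23,Lut26}. The known results on higher correlations of spectra involve random parameters. VanderKam \cite{Van00} treated the $k$-point correlation of almost every flat torus of dimension at least $2k$. Aistleitner, Blomer, and Radziwi\l\l\ \cite{ABR} obtained the triple correlation of two-dimensional tori on average. Sinai \cite{Sin91} and Major \cite{Maj92} proved Poisson laws for lattice points in random strips. For sequences modulo one, Lutsko and Technau \cite{LT} proved full Poisson statistics for certain explicit slowly growing sequences, and Lutsko, Rome, and Technau \cite{LRT26} studied higher correlations of $\alpha n^d$ for almost every $\alpha$.

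Theorem~\ref{thm:guide} rests on the classical principle that large independent displacements turn a uniformly spread point set into a Poisson process \cite{Dob56}. In our case the displacements are deterministic, and Weyl sums supply their independence.

\subsection{Structure of the paper}
In Section~2 we study the set of possible differences of nearby eigenvalues, outline the proof of Theorem~\ref{thm:count}, and deduce Theorem~\ref{thm:main} and Corollary~\ref{cor:gaps} from it. In Section~3 we prove Theorem~\ref{thm:moment} and describe the tame matrices. Section~4 contains the avoidance estimates, and Section~5 completes the proof of Theorem~\ref{thm:count}. Section~6 proves Theorem~\ref{thm:guide} and is independent of Sections~2--5.

\section{Preliminaries and overview of the proofs}

We write $\|\cdot\|$ for the supremum norm, $|\cdot|$ for the Euclidean norm, and $e(t)=e^{2\pi it}$. In Sections~2--5 the assumptions of Theorem~\ref{thm:main} are in force and $T$ is large. Implied constants may depend on the forms, $\omega$, $F$, $\eps$ and $\eta$, except that the constants in the exponents $O(\eps)$ and $O(\eta)$ depend only on $b$ and $d$. We choose $\eta$ small in terms of $b$ and $d$, and then $\eps$ much smaller than $\eta$. Put
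\[
n=b+d,\qquad R=T^{2b/n}.
\]

\subsection{Differences of eigenvalues}
Let $p(m)=(Q_1(m^1),\dots,Q_b(m^b))$, and let $y(x)=(y^1(x),\dots,y^b(x))$ with $y^j(x)=\nabla Q_j(x^j)$. Then $y$ is an invertible linear map of $\R^d$ with integer matrix. For $v=(h,x)\in\R^b\times\R^d$ put
\[
\ell(v)=\sum_{j=1}^b\lambda_j\big(h^j-a^j\cdot y^j(x)\big)=\omega\cdot(h,-y(x)).
\]
We have
\begin{gather}
Q_j(m^j+x^j)-Q_j(m^j)=y^j(x)\cdot m^j+Q_j(x^j),\label{eq:linear}\\
E(m+x)-E(m)=\ell\big(p(m+x)-p(m),\,x\big).\label{eq:diff}
\end{gather}
By \eqref{eq:dio} and \eqref{eq:diff}, the eigenvalues are simple. Define a norm on $\R^n$ and a set of integer vectors by
\[
\|v\|_T=\max\big(T^{-2}\|h\|,\ T^{-1}\|y(x)\|,\ T^{d-2}|\ell(v)|\big),\qquad
\cB(Y)=\{v\in\Z^n:\|v\|_T\le Y\}.
\]
Let $\pi_j(v)\in\R^D$ be the vector formed by the first $D=2b$ coordinates of $y^j(x)$. The following lemma is our only use of the Diophantine condition in Sections~3--5.

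\begin{lem}\label{lem:bohr}
Let $1\le Y\le T^{1/(2n)}$.
\begin{enumerate}
\item For each $j$, every fiber of $\pi_j$ on $\cB(Y)$ has $\ll Y^nT^{O(\eps)}$ elements.
\item If $v\in\cB(Y)$ and $\pi_j(v)=0$ for all $j$, then $v=0$.
\item There is a basis $g_1,\dots,g_n$ of $\Z^n$ with $\|g_i\|_T\ll T^{O(\eps)}/R$, in which every element of $\cB(Y)$ has coordinates $\ll YRT^{O(\eps)}$.
\item Let $Y$ and $t$ be bounded. Then $\#\cB(Y)\ll T^{2b+O(\eps)}$, and a nonzero polynomial of bounded degree on $(\R^n)^t$ vanishes at $\ll T^{2bt+O(\eps)}/R$ points of $\cB(Y)^t$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $0\ne v\in\cB(2Y)$ and that $s$ of the coordinates of $y(x)$ vanish. Apply \eqref{eq:dio} with $i_0$ the index of $h^1$. This gives
\begin{equation}\label{eq:sep}
|\ell(v)|\gg Y^{1-n}\,T^{2-d}\,T^{s-2b-O(\eps)}.
\end{equation}
With $s=D$, this shows that the values of $\ell$ on a fiber of $\pi_j$ are separated by $\gg Y^{1-n}T^{2-d-O(\eps)}$. They lie in an interval of length $2YT^{2-d}$, so (1) follows. With $s=bD>2b$, the bound \eqref{eq:sep} contradicts $|\ell(v)|\le YT^{2-d}$. This proves (2).

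Now let $v\in\Z^n$ and $0<\tau=\|v\|_T\le1$. By (2) we have $x\ne0$, hence $\tau\ge1/T$. Then \eqref{eq:dio} gives
\[
\tau T^{2-d}\ge|\ell(v)|\gg(\tau T^2)^{1-b}(\tau T)^{-d}T^{-O(\eps)},
\]
so $\tau\gg T^{-O(\eps)}/R$. The unit ball of $\|\cdot\|_T$ has volume $\asymp T^{2b}=R^n$. By Minkowski's second theorem, all successive minima of $\Z^n$ for this norm are $T^{O(\eps)}/R$. A reduced basis satisfies $\|\sum c_ig_i\|_T\asymp\max|c_i|\,\|g_i\|_T$, and (3) follows. Finally, (4) follows from (3), since a nonzero polynomial of bounded degree vanishes on a proportion $O(1/K)$ of a grid of side $K$.
\end{proof}

\subsection{Outline of the proof of Theorem~\ref{thm:count}}
To a tuple counted by $\cN_T(F)$ we attach the vectors
\[
v_i=\big(p(m_i)-p(m_0),\,m_i-m_0\big),\qquad 1\le i\le r.
\]
They lie in $\cB(Y)$ for a constant $Y$. Once they are fixed, \eqref{eq:linear} shows that the point $m_0$ has to solve $r$ \emph{linear} equations in each of the $b$ blocks. The number of solutions is controlled by the product of $b$ values of $\alpha$.

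The set $\cB(Y)$ has only about $T^{2b}$ elements, so the different blocks are far from independent. However, by Lemma~\ref{lem:bohr}(1), each single projection $\pi_j$ is almost injective on it and so spreads it over a box with about $T^{2b}$ points. H\"older's inequality therefore reduces the problem to the $b$-th moment of $\alpha$ over all matrices. This disposes of the wild matrices. The tame matrices of rank less than $r$ attain the critical moment, and we remove them by a direct count which uses that the points $m_i$ are distinct. For tame matrices of rank $r$ the linear equations can be counted by major arcs alone.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:gaps} from Theorem~\ref{thm:count}}
Let $r=k-1$ and
\[
\varrho(u)=\tfrac d2c_Qu^{d/2-1}=\int_{Q=u}\frac{d\sigma}{|\nabla Q|}.
\]
Take $g\in C_c^\infty(\R^r)$ and $\varphi,\varphi_1\in C_c^\infty((0,\infty))$ with $\varphi_1=1$ near the support of $\varphi$. Put
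\[
F(z_0,\dots,z_r,s)=\varphi(Q(z_0))\,g\big(\varrho(Q(z_0))s\big)\prod_{i=1}^r\varphi_1(Q(z_i)).
\]
Then $J_F(z)=\varphi(Q(z))\int g$. If $E(m_0)\asymp T^2$, then
\[
\xi(m_i)-\xi(m_0)=\varrho(Q(m_0/T))\,T^{d-2}\big(E(m_i)-E(m_0)\big)+O(T^{-1})
\]
whenever either side is bounded. We apply Theorem~\ref{thm:count} to $F$, and to a fixed majorant in order to absorb the errors $O(T^{-1})$. This gives
\[
\sum_{m_0,\dots,m_r\text{ distinct}}\varphi(T^{-2}E(m_0))\,g\big((\xi(m_i)-\xi(m_0))_i\big)
=T^d\int\varphi(Q(z))\,dz\int g+o(T^d).
\]
By approximation from above and below, we may take $\varphi=\mathbf 1_{(1/2,1]}$, and we may take $g$ continuous or the indicator function of a box. Summing over dyadic ranges of $E(m_0)$ proves Theorem~\ref{thm:main}.

For the corollary, let $Z_i$ be the number of levels in $(\xi_i,\xi_i+s]$. For $r\le b-1$, the average of $\binom{Z_i}{r}$ over $i\le N$ tends to $s^r/r!$. By the Bonferroni inequalities, every limit point of the frequency of $Z_i=0$ lies between the Taylor polynomials of $e^{-s}$ of degrees $b-2$ and $b-1$. So does $e^{-s}$, and the corollary follows.\qed

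\section{The Margulis function}

In this section $X$ denotes an integer $r\times D$ matrix with $\|X\|\le CT$.

\subsection{Proof of the moment estimate}
We use Schmidt's theorem \cite{Sch68} that $\R^D$ has $O(H^D)$ rational subspaces $W$ with $H(W)\le H$.

\begin{proof}[Proof of Theorem~\ref{thm:moment}]
Let $W$ attain the maximum in \eqref{eq:alpha}, and let $w=\dim W$. If $w=0$, then $X=0$, which is tame and contributes $1$.

Suppose that $w\ge1$, and let $l$ be the last successive minimum of $W\cap\Z^D$. If $l$ exceeds the lengths of all rows of $X$, then the rows lie in the span $W'$ of vectors attaining the first $w-1$ minima, and $H(W')\ll H(W)/l$. Replacing $W$ by $W'$ multiplies the quantity in \eqref{eq:alpha} by $\gg Ml$, which contradicts maximality. Hence $l\ll T$. It follows that $H(W)\ll T^w$, and that $W$ contains $\ll T^w/H(W)$ integer vectors of norm at most $CT$.

The matrices having a maximizer $W$ with $\dim W=w$ and $H/2<H(W)\le H$ therefore contribute
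\[
\ll H^D\Big(\frac{T^w}H\Big)^r(M^wH)^{-b}=T^{\eps wb}\Big(\frac H{T^w}\Big)^{b-r}.
\]
Here $b-r\ge1$. Summing over dyadic $H\ll T^w$ gives the first bound, and summing over dyadic $H\ll T^{w-\eta}$ gives the second.
\end{proof}

\subsection{Resonant frequencies}
Let
\[
\fS(X)=\big\{\theta\in(\R/\Z)^r:\ \operatorname{dist}(\theta X,\Z^D)\le1/(2M)\big\},
\]
where the distance is Euclidean.

\begin{lem}\label{lem:measure}
The measure of $\fS(X)$ is $\ll\alpha(X)$.
\end{lem}

\begin{proof}
Let $K=\lceil M/2\rceil$, and let $f(u)=\prod_{l=1}^D|K^{-1}\sum_{0\le j<K}e(ju_l)|^2$. Then $f(\theta X)\gg1$ on $\fS(X)$. The Fourier coefficients of $f$ are $O(M^{-D})$ and are supported in $\|m\|\le M$. Integrating over $\theta$, we bound the measure by
\[
\ll M^{-D}\,\#\{m\in\Z^D:\|m\|\le M,\ Xm=0\}.
\]
By the Lipschitz principle \cite[Lemma~2]{Sch68}, the number of such $m$ is $\ll\max M^{\dim L}/H(L)$, where $L$ runs over the rational subspaces of $\ker X$. Now put $W=L^\perp$ and use $H(W)=H(L)$.
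\end{proof}

From now on let $P=T^{2\eta}$.

\begin{lem}[Tame matrices]\label{lem:tame}
Let $X$ be tame of rank $\rho$, and let $V$ be its row space.
\begin{enumerate}
\item We have $\alpha(X)\ll T^{-2\rho+O(\eta)}$, and $V$ contains $\ll T^\eta$ integer vectors of norm at most $CT$.
\item If $\rho=r$, then every $\theta\in\fS(X)$ lies within $P/T^2$ of a rational vector with denominator at most $P$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $H(V)\ll T^\rho$, we have $\alpha(X)\gg T^{-2\rho}$. If $W$ is a maximizer of dimension $w$, tameness gives $\alpha(X)\le T^{-2w+\eta+\eps D}$. Hence $w=\rho$. So $V$ is the only maximizer, and $H(V)\ge T^{\rho-\eta}$. The successive minima of $V\cap\Z^D$ are $O(T)$, and (1) follows.

For (2), lift $\theta$ to $\R^r$ and choose $u\in\Z^D$ with $|\theta X-u|\le1/(2M)$. If $u\notin V$, then
\[
H(V+\R u)\le H(V)\operatorname{dist}(u,V)\le H(V)/(2M),
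\]
which contradicts the maximality of $V$. So $u\in V$. The rows of $X$ generate a subgroup of $V\cap\Z^D$ of index $q\ll T^r/H(V)\le T^\eta$. Therefore $u=q^{-1}cX$ with $c\in\Z^r$.

The $r$ singular values of $X$ are $O(T)$, and their product is $qH(V)\ge T^{r-\eta}$. Each of them is therefore $\gg T^{1-\eta}$. Thus $|\theta-c/q|\ll T^{-2+\eta+\eps}$.
\end{proof}

\section{Avoidance estimates}

Fix a constant $C\ge1$ and let $\cB=\cB(C)$. For $\bv=(v_1,\dots,v_r)\in\cB^r$ with $v_i=(h_i,x_i)$, let $X^j=X^j(\bv)$ be the matrix with rows $\pi_j(v_1),\dots,\pi_j(v_r)$. Put
\[
A(\bv)=\prod_{j=1}^b\alpha(X^j).
\]
We call $\bv$ \emph{wild} if some $X^j$ is wild, \emph{regular} if every $X^j$ is tame of rank $r$, and \emph{degenerate} in all other cases. We call $\bv$ \emph{realizable} if $x_1,\dots,x_r$ are distinct and nonzero, and there is $m\in\Z^d$ with $h_i=p(m+x_i)-p(m)$ for all $i$.

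\begin{prop}[Wild tuples]\label{prop:wild}
We have $\sum_{\bv\text{ wild}}A(\bv)\ll T^{-\eta/b+O(\eps)}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:bohr}(1), for each $j$ the map $\bv\mapsto X^j(\bv)$ has fibers of size $\ll T^{O(\eps)}$. By H\"older's inequality, the tuples for which a given $X^j$ is wild contribute
\[
\ll T^{O(\eps)}\Big(\sum_{X\text{ wild}}\alpha(X)^b\Big)^{1/b}\Big(\sum_X\alpha(X)^b\Big)^{(b-1)/b},
\]
where $\|X\|\le CT$ in both sums. Now apply Theorem~\ref{thm:moment}.
\end{proof}

\begin{prop}[Degenerate tuples]\label{prop:deg}
The sum of $A(\bv)$ over all $\bv$ that are degenerate and realizable is $\ll T^{O(\eta)}/R$.
\end{prop}

\begin{proof}
Call a pair $(i,j)$ \emph{dependent} if the $i$-th row of $X^j$ lies in the span of the preceding rows. For $i=1$ this means that the row is zero. There are $O(1)$ possibilities for the set of dependent pairs, and we fix one. Let $s_i$ be the number of $j$ for which $(i,j)$ is dependent. Not all $s_i$ vanish. The ranks of the $X^j$ add up to $\sum_i(b-s_i)$, so Lemma~\ref{lem:tame}(1) gives
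\begin{equation}\label{eq:Abound}
A(\bv)\ll T^{O(\eta)}\prod_{i=1}^rT^{-2(b-s_i)}.
\end{equation}

We choose $v_1,\dots,v_r$ in turn. There are always $\ll T^{2b+O(\eps)}$ choices for $v_i$. If $s_i\ge1$, then for some $j$ the vector $\pi_j(v_i)$ lies in the span of $\pi_j(v_1),\dots,\pi_j(v_{i-1})$. This span is contained in the row space of a tame matrix. By Lemma~\ref{lem:tame}(1) and Lemma~\ref{lem:bohr}(1), there are then only $\ll T^{O(\eta)}$ choices for $v_i$. Together with \eqref{eq:Abound}, this bounds the sum by
\[
\ll T^{O(\eta)}\prod_{i:\,s_i\ge1}T^{-2(b-s_i)}.
\]
Since $R<T^2$, this is sufficient unless every $s_i$ is $0$ or $b$.

In the remaining case, let $t+1$ be the first index with $s_{t+1}=b$. It suffices to show that $t\ge1$ and that there are only $\ll T^{2bt+O(\eta)}/R$ possibilities for $(v_1,\dots,v_t)$.

For each $j$, the vectors $\pi_j(v_1),\dots,\pi_j(v_t)$ are linearly independent, and
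\[
\pi_j(v_{t+1})=\sum_{l=1}^tc_l^j\,\pi_j(v_l).
\]
Their span contains $\ll T^\eta$ integer vectors of norm at most $CT$. Hence all these vectors have coordinates $\ll T^\eta$ in a reduced basis of the integer lattice of the span. By Cramer's rule, the $c_l^j$ are rational, with a common denominator $q\ll T^{O(\eta)}$ and numerators $\ll T^{O(\eta)}$. The vector
\[
u=q\Big(v_{t+1}-\sum_{l=1}^tc_l^1v_l\Big)
\]
lies in $\cB(T^{O(\eta)})$ and satisfies $\pi_1(u)=0$. By Lemma~\ref{lem:bohr}(1), there are $\ll T^{O(\eta)}$ possibilities for the data $(c,q,u)$. We fix these data and show that $(v_1,\dots,v_t)$ is a zero of a nonzero polynomial of degree at most two. Lemma~\ref{lem:bohr}(4) then completes the proof.

\textbf{Case 1.} $c^j\ne c^1$ for some $j$. Then $t\ge1$, and
\[
q\sum_{l=1}^t(c_l^j-c_l^1)\,\pi_j(v_l)=\pi_j(u)
\]
is a nontrivial affine equation.

\textbf{Case 2.} All $c^j$ equal one vector $c$. This includes the case $t=0$. Then $\pi_j(u)=0$ for all $j$, so $u=0$ by Lemma~\ref{lem:bohr}(2). Thus $v_{t+1}=\sum c_lv_l$. Since $\bv$ is realizable, \eqref{eq:linear} gives $h_i^1=y^1(x_i)\cdot m^1+Q_1(x_i^1)$ for some $m$ and all $i$. Eliminating the linear terms, we get
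\[
Q_1\Big(\sum_{l=1}^tc_lx_l^1\Big)=\sum_{l=1}^tc_lQ_1(x_l^1).
\]
This is an identity in $x_1^1,\dots,x_t^1$ only if $c_l^2=c_l$ for all $l$ and $c_lc_{l'}=0$ for $l\ne l'$. In that event $x_{t+1}$ is zero or equals one of $x_1,\dots,x_t$, contrary to realizability. So $t\ge1$ and the equation is nontrivial.
\end{proof}

\section{Proof of the counting theorem}

\subsection{Reduction to the major arcs}
Choose $\Phi\in C_c^\infty(\R^b)$ equal to $1$ on $p(z_i)-p(z_0)+[-1,1]^b$ whenever $(z_0,\dots,z_r,s)\in\operatorname{supp}F$. For $\bv\in(\R^n)^r$ and $m\in\Z^d$ put
\[
G_\bv(m)=F\Big(\frac mT,\frac{m+x_1}T,\dots,\frac{m+x_r}T,\big(T^{d-2}\ell(v_i)\big)_i\Big)\prod_{i=1}^r\Phi(T^{-2}h_i),
\]
\[
t_i^j=y^j(x_i)\cdot m^j+Q_j(x_i^j)-h_i^j .
\]
There is a constant $C$ such that $G_\bv=0$ unless $\|v_i\|_T\le C$ for all $i$. We use this $C$ in Section~4. For $\bv\in\cB^r$ and $\Theta=(\theta_i^j)\in(\R/\Z)^{rb}$ let
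\[
S_\bv(\Theta)=\sum_{m\in\Z^d}G_\bv(m)\,e\Big(\sum_{i,j}\theta_i^jt_i^j\Big),\qquad N_\bv=\int S_\bv(\Theta)\,d\Theta .
\]
The integral picks out those $m$ for which all $t_i^j$ vanish. By \eqref{eq:linear} and \eqref{eq:diff},
\begin{equation}\label{eq:NT}
\cN_T(F)=\sum_{\bv\text{ realizable}}N_\bv .
\end{equation}

The phase in $S_\bv$ is linear in $m$, and $G_\bv$ is smooth at scale $T$, uniformly in $\bv$. We always have $S_\bv\ll T^d$. By Poisson summation, $S_\bv(\Theta)$ is smaller than any power of $1/T$ unless $(\theta_1^j,\dots,\theta_r^j)\in\fS(X^j)$ for every $j$. Lemma~\ref{lem:measure} therefore gives
\begin{equation}\label{eq:L1}
\int|S_\bv(\Theta)|\,d\Theta\ll T^dA(\bv).
\end{equation}
The negligible part is absorbed here because $A(\bv)\gg T^{-2rb}$.

Fix a smooth function $0\le\phi\le1$ which equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. Let
\[
\chi(\theta)=\sum_{\substack{c/q\text{ reduced}\\ q\le P}}\phi\big(T^2P^{-1}(\theta-c/q)\big),\qquad
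N_\bv^\flat=\int S_\bv(\Theta)\prod_{i,j}\chi(\theta_i^j)\,d\Theta .
\]
The summands of $\chi$ have disjoint supports. So $\chi$ is a function on $\R/\Z$ with $0\le\chi\le1$ and $\int\chi\ll P^3/T^2$.

We compare \eqref{eq:NT} with the sum of $N_\bv^\flat$ over all $\bv\in\cB^r$.
\begin{itemize}
\item If $\bv$ is regular, then $N_\bv-N_\bv^\flat$ is negligible, by Lemma~\ref{lem:tame}(2). The $x_i$ are distinct and nonzero in this case, so $N_\bv=0$ unless $\bv$ is realizable.
\item The wild tuples contribute $\ll T^{d-\eta/b+O(\eps)}$ to both sums, by \eqref{eq:L1} and Proposition~\ref{prop:wild}.
\item The degenerate tuples contribute $\ll T^{d+O(\eta)}/R$ to \eqref{eq:NT}, by \eqref{eq:L1} and Proposition~\ref{prop:deg}.
\item On a degenerate tuple, the first $r\times r$ minor of some $X^j$ vanishes. By Lemma~\ref{lem:bohr}(4) there are $\ll T^{2br+O(\eps)}/R$ such tuples, and each has $N_\bv^\flat\ll T^d(P^3/T^2)^{rb}$. They contribute $\ll T^{d+O(\eta)}/R$ to the second sum.
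\end{itemize}
Thus
\begin{equation}\label{eq:reduction}
\cN_T(F)=\sum_{\bv\in\cB^r}N_\bv^\flat+O\big(T^{d-\eta/b+O(\eps)}+T^{d+O(\eta)}/R\big).
\end{equation}

\subsection{The main term}
Let $c_q$ denote the Ramanujan sum, and let $\kappa(t)=\int_\R\phi(T^2\theta/P)e(\theta t)\,d\theta$. For $t\in\Z$ we have $\int_{\R/\Z}\chi(\theta)e(\theta t)\,d\theta=\kappa(t)\sum_{q\le P}c_q(t)$. Hence
\[
\sum_\bv N_\bv^\flat=\sum_{m\in\Z^d}\ \sum_{q_{ij}\le P}\ \sum_{\bv\in(\Z^n)^r}\Psi_m(\bv)\prod_{i,j}c_{q_{ij}}(t_i^j),
\qquad \Psi_m(\bv)=G_\bv(m)\prod_{i,j}\kappa(t_i^j).
\]
Only $O(T^d)$ values of $m$ occur. Fix $m$ and the $q_{ij}$, and let $q=\prod q_{ij}\le P^{rb}$.

The product of Ramanujan sums is periodic in $\bv$ modulo $q$. Averaging over the variables $h_i^j$, we see that its mean value is $1$ if $q=1$, and $0$ otherwise.

The function $\Psi_m$ is supported on a set of volume $O(T^{2br})$, and its Lipschitz constant with respect to $\|\cdot\|_T$ is $\ll P(P/T^2)^{rb}$. By Lemma~\ref{lem:bohr}(3), the lattice $q(\Z^n)^r$ has a fundamental parallelepiped of diameter $\ll qT^{O(\eps)}/R$ in this norm. The sum of $\Psi_m$ over any residue class modulo $q$ is therefore
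\[
q^{-nr}\Big(\int\Psi_m+O\big(T^{O(\eta)}/R\big)\Big).
\]
It follows that
\begin{equation}\label{eq:major}
\sum_\bv N_\bv^\flat=\sum_m\int_{(\R^n)^r}\Psi_m(\bv)\,d\bv+O\big(T^{d+O(\eta)}/R\big).
\end{equation}

In the integral, put $z_0=m/T$ and change variables from $(h_i,x_i)$ to $t_i=(t_i^j)_j$ and $z_i=(m+x_i)/T$. The Jacobian is $T^{dr}$, and by \eqref{eq:diff}
\[
T^{d-2}\ell(v_i)=T^d\Big(Q(z_i-a/T)-Q(z_0-a/T)-T^{-2}\sum_j\lambda_jt_i^j\Big).
\]
Fix the $t_i$ and integrate $T^{dr}G_\bv(m)$ over $z_1,\dots,z_r$. The gradient of $Q$ does not vanish on the region of integration, so the coarea formula shows that the result is $O(1)$. If $\|t_i\|\le T^2P^{-1/2}$ for all $i$, then the factors $\Phi$ equal $1$, and the result is $J_F(z_0)+O(P^{-1/2})$. We also have
\[
\int\kappa=1,\qquad\int|\kappa|\ll1,\qquad\int_{|t|>T^2P^{-1/2}}|\kappa|\ll P^{-1/2}.
\]
Hence $\int\Psi_m=J_F(m/T)+O(T^{-\eta})$. The sum over $m$ in \eqref{eq:major} is thus $T^d\int J_F+O(T^{d-\eta})$.

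Choose $\eta$ so small that the terms $T^{O(\eta)}/R$ are at most $T^{-\eta}$, and then choose $\eps$ small. Now \eqref{eq:reduction} and \eqref{eq:major} prove Theorem~\ref{thm:count} with $\delta=\eta/(2b)$.\qed

\section{A waveguide with Poisson spectrum}

In this section we prove Theorem~\ref{thm:guide}. The notation of Sections~2--5 is no longer in force. By separation of variables, the eigenvalues are the numbers
\[
\mu+B(s),\qquad B(s)=\sqrt2\,s_1^2+\sqrt3\,s_2^2,\qquad s\in\N^2,
\]
where $\N=\{1,2,\dots\}$ and $\mu$ runs over the eigenvalues of $-d^2/dx^2+x^2+V$ on $\R$. Let $c_0=\pi/(4\cdot6^{1/4})$ be the area of the region $\{B\le1\}$ in the positive quadrant.

\subsection{The perturbed oscillator}
Asymptotic formulas of the following type are well known; see for instance \cite{CKK04}. We give a proof because we need the error term $o(1/n)$.

\begin{lem}\label{lem:osc}
Apart from finitely many, the eigenvalues of $-d^2/dx^2+x^2+V$ form a sequence $(\mu_n)_{n\ge n_0}$ with
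\[
\mu_n=2n+1+A(n)\cos\varphi(n)+o(1/n),\qquad\varphi(n)=2\sqrt{2n+1}+\pi n.
\]
Here $A$ is a smooth function with $|A(n)|\sim(\log n)^3/(4n)$ and $A'(n)\ll(\log n)^3/n^2$.
\end{lem}

\begin{proof}
Write $\mu=k^2=2\nu+1$. Let $W\in L^1([0,2])$ be real, and let $u\ne0$ be a real solution of $-u''+Wu=k^2u$. Put $u=\varrho\cos\vartheta$ and $u'=-k\varrho\sin\vartheta$. Then
\[
\vartheta'=k-\frac{W}{2k}(1+\cos2\vartheta).
\]
The functions $\psi(x)=k(\vartheta(x)-\vartheta(0)-kx)$ form a bounded equicontinuous family. Expand $\cos2\vartheta$ to first order in $\psi/k$. The linear term contributes $k^{-2}$ times an oscillatory integral of $W\psi$. This integral tends to zero by the Riemann--Lebesgue lemma, because the functions $W\psi$ lie in a compact subset of $L^1$. Hence, uniformly in $\vartheta(0)$,
\begin{equation}\label{eq:prufer}
\vartheta(2)=\vartheta(0)+2k-\frac1{2k}\int_0^2W(x)\big(1+\cos(2kx+2\vartheta(0))\big)\,dx+o(k^{-2}).
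\end{equation}

We apply this to two solutions. The first is the even or the odd solution for $W=x^2+V$, for which $\vartheta(0)=0$ or $\pi/2$ respectively. The second is the solution $D_\nu(\sqrt2x)$ for $W=x^2$, which decays at $+\infty$. Here $D_\nu$ is Weber's function, and we call its angle $\vartheta_+$. The values of $D_\nu$ and $D_\nu'$ at zero, together with the reflection formula, give
\[
\tan\vartheta_+(0)=-\frac2k\,\frac{\Gamma(1+\nu/2)}{\Gamma((1+\nu)/2)}\tan\frac{\pi\nu}2 .
\]
By Stirling's formula we may take $\vartheta_+(0)=-\pi\nu/2+O(k^{-4})$.

The potential $V$ is even and vanishes outside $[-2,2]$. So $\mu$ is an eigenvalue of the given parity exactly when $\vartheta(2)-\vartheta_+(2)\in\pi\Z$. By \eqref{eq:prufer}, this difference equals $\vartheta(0)+\pi\nu/2+O(1/k)$. By Sturm's oscillation theory, it attains each large multiple of $\pi$ exactly once. We thus obtain one eigenvalue with $\nu=n+O(1/k)$ for each large $n$, and it has the parity of $n$.

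At this eigenvalue $\vartheta_+(0)\equiv\vartheta(0)+O(1/k)\pmod\pi$. Therefore the contributions of $x^2$ to the two instances of \eqref{eq:prufer} cancel up to $O(k^{-3})$, and
\[
\mu_n-(2n+1)=2(\nu-n)=\frac1{\pi k}\int_\R V(x)\big(1+(-1)^n\cos2kx\big)\,dx+o(k^{-2}).
\]
We have $\int V=0$ and $\int V(x)\cos\zeta x\,dx=2\cos\zeta\int U(x)\cos\zeta x\,dx$.

For $\zeta>0$, the distributional cosine transform of $|x|^\sigma$ is $-2\Gamma(1+\sigma)\sin(\pi\sigma/2)\zeta^{-1-\sigma}$. Differentiate this four times at $\sigma=0$, and note that $U+\log^4|x|$ has an integrable second derivative on $\R$. We obtain
\[
\int U(x)\cos\zeta x\,dx=\frac{\Pi(\log\zeta)}\zeta+O(\zeta^{-2}),
\]
where $\Pi$ is a real cubic polynomial with leading coefficient $-4\pi$. It follows that $k=\sqrt{2n+1}+O(k^{-2})$. The lemma now holds with
\[
A(n)=\frac{\Pi\big(\log(2\sqrt{2n+1})\big)}{\pi(2n+1)}.\qedhere
\]
\end{proof}

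In particular, the number of eigenvalues $\Lambda_i\le T$ is asymptotic to $c_0T^2/4$, so that $\xi_i\sim i$.

\subsection{The unperturbed levels}
Let $T$ be large, and put
\[
L=(\log T)^3,\qquad J=\lfloor T/L^2\rfloor .
\]
Let $t$ be uniformly distributed in $[T,T+2)$. For $s\in\Z^2$ define $n_s\in\Z$ and $\delta_s\in(-1,1]$ by
\[
2n_s+1+B(s)=t+\delta_s .
\]
We shall show that the unperturbed levels within $O(L/T)$ of $t$ are usually evenly spread and have well separated indices $n_s$. The next lemma uses a lattice point argument of the kind found in \cite{HB10}.

\begin{lem}\label{lem:fourth}
Let $\gamma\in\{\sqrt2,\sqrt3\}$, let $w\in C_c^\infty(\R)$ be real, and let $S(l)=\sum_{s\in\Z}w(s/\sqrt T)e(l\gamma s^2/2)$. For every $K\ge1$,
\[
\sum_{1\le l\le K}|S(l)|^4\ll T^2\Big(\frac KT\log^2T+\Big(\frac KT\Big)^{1/2}\log T\Big).
\]
\end{lem}

\begin{proof}
Let $\lambda(l)\ge T^{-1/2}$ be the first minimum of the unimodular lattice
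\[
\Gamma_l=\big\{\big(x/\sqrt T,\ \sqrt T(xl\gamma-p)\big):x,p\in\Z\big\}.
\]
Weyl differencing and Poisson summation give
\[
|S(l)|^2\ll\sqrt T\sum_{v\in\Gamma_l}(1+|v|)^{-3}\ll\sqrt T/\lambda(l).
\]
The $l$ with $\lambda(l)\gg1$ therefore contribute $O(KT)$.

Let $1\le X\le\sqrt T/2$ be dyadic, and suppose that $\lambda(l)\le X/\sqrt T$. Then there are $1\le x\le X$ and $p\in\Z$ such that $n=xl$ satisfies $1\le n\le XK$ and $|n\gamma-p|\le X/T$. Rescale the lattice $\{(n,n\gamma-p)\}$ by an area-preserving diagonal map, so that this box becomes a square of side $\asymp\sigma=X(K/T)^{1/2}$. Since $\gamma$ is badly approximable, the rescaled lattice has first minimum $\gg1$. Its sublattice defined by $x\mid n$ has covolume $x$, and so has $\ll\sigma^2/x+\sigma$ nonzero points in the square.

Summing over $x$, we find $\ll\sigma^2\log T+\sigma X$ values of $l$. Those with $\lambda(l)\asymp X/\sqrt T$ have $|S(l)|^4\ll T^2/X^2$. Summing over $X$ proves the lemma.
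\end{proof}

\begin{lem}[Law of large numbers]\label{lem:lln}
Let $g$ be a bounded, compactly supported function on $\R^2\times\R$ which is continuous almost everywhere. Then, in probability as $T\to\infty$,
\[
\frac1L\sum_{s\in\Z^2}g\Big(\frac s{\sqrt T},\frac{T\delta_s}L\Big)\longrightarrow\frac12\int g .
\]
\end{lem}

\begin{proof}
By approximation from above and below, it suffices to treat $g=w_1\otimes w_2\otimes\psi$ with smooth compactly supported factors. Let $S_1$ and $S_2$ be the sums in Lemma~\ref{lem:fourth} for $(\sqrt2,w_1)$ and $(\sqrt3,w_2)$. As a function of $t$, the left side has the Fourier expansion
\[
\frac1{2T}\sum_{l\in\Z}\widehat\psi\Big(\frac{lL}{2T}\Big)S_1(l)S_2(l)\,e\big(l(1-t)/2\big).
\]
The constant term tends to $\frac12\int g$. By Parseval's identity, the Cauchy--Schwarz inequality, Lemma~\ref{lem:fourth} and the rapid decay of $\widehat\psi$, the variance is
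\[
\ll L^{-1}\log^2T+L^{-1/2}\log T=o(1).\qedhere
\]
\end{proof}

\begin{lem}[Separation]\label{lem:apart}
Fix $C>0$ and $0<\tau<1/2$. With probability tending to one, any two distinct $s,s'\in\N^2$ with $B(s),B(s')\le T$ and $|\delta_s|,|\delta_{s'}|\le CL/T$ satisfy $|n_s-n_{s'}|>T^{1-\tau}$.
\end{lem}

\begin{proof}
For a pair violating the conclusion, let $h_0=n_s-n_{s'}$ and $h_i=s_i^2-s_i'^2$ for $i=1,2$. Then $(h_1,h_2)\ne0$ and
\[
|h_0|\le T^{1-\tau},\qquad|h_1|,|h_2|\le T,\qquad|2h_0+\sqrt2h_1+\sqrt3h_2|\le2CL/T.
\]
These conditions do not involve $t$. The vector $(2,\sqrt2,\sqrt3)$ is strongly Diophantine. By \eqref{eq:dio}, the values of the linear form on this box are $T^{-2+\tau-o(1)}$-separated, so there are at most $T^{1-\tau+o(1)}$ solutions $h$.

A solution with $h_1h_2\ne0$ comes from $T^{o(1)}$ pairs $(s,s')$, by the divisor bound. There are $O(L)$ solutions with $h_1h_2=0$, because $\sqrt2$ and $\sqrt3$ are badly approximable. Each of these comes from at most $T^{1/2+o(1)}$ pairs.

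Hence at most $T^{1-\tau+o(1)}$ pairs can occur. For each of them, the event $|\delta_s|\le CL/T$ has probability $O(L/T)$.
\end{proof}

\subsection{Independence of the phases}

\begin{lem}\label{lem:phases}
Fix $r\ge1$ and $\epsilon>0$. There is $0<\tau<1/2$ with the following property. If $n_1,\dots,n_r\in[\epsilon T/3,T]$ are $T^{1-\tau}$-separated integers, then the points
\[
\big(\varphi(n_1+j),\dots,\varphi(n_r+j)\big),\qquad0\le j<J,
\]
have discrepancy $O(T^{-\tau})$ in $(\R/2\pi\Z)^r$.
\end{lem}

\begin{proof}
We may restrict $j$ to one parity class, so that the terms $\pi(n_i+j)$ are constant modulo $2\pi$. For $c\in\Z^r$ with $0<\|c\|\le T^\tau$ let
\[
f(x)=\pi^{-1}\sum_ic_i\sqrt{2(n_i+x)+1},\qquad0\le x\le J.
\]
For $1\le l\le r+1$, the quantity $F_l(x)=T^{l-1/2}f^{(l)}(x)$ is a nonzero constant multiple of $\sum_ic_iz_i^{l-1/2}$, where $z_i=T/(2(n_i+x)+1)$. The $z_i$ are of size $\asymp1$ and are separated by $\gg T^{-\tau}$. Hence $F_l\ll T^\tau$, and inverting a Vandermonde matrix gives $\max_{l\le r}|F_l(x)|\gg T^{-r\tau}$.

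We can therefore split $[0,J]$ into $T^{O_r(\tau)}$ intervals, on each of which $|F_l|\gg T^{-r\tau}$ for one fixed $l\le r$. Van der Corput's lemma for $l\ge2$, and integration by parts for $l=1$, give
\[
\int_0^Je(f(x))\,dx\ll T^{1-1/(2r)+O_r(\tau)}.
\]
The sum of $e(f(j))$ over a parity class differs from half of this integral by $\ll1+J\sup|f'|\ll T^{1/2+\tau}$. For small $\tau$, the lemma follows from the Erd\H os--Tur\'an--Koksma inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:guide}}
Let $\rho=c_0T/2$, and let $j$ be uniformly distributed in $\{0,\dots,J-1\}$ and independent of $t$. Let $Z(I)$ be the number of eigenvalues in $t+2j+I/\rho$.

The energy $t+2j$ is uniform in $[T,T+2J)$, and on this block the unfolding map has derivative $(1+o(1))\rho$. The uniform measure on $[0,N]$ in the unfolded variable is, up to $o(1)$, a mixture of the images of such blocks with $T\to\infty$. It therefore suffices to show that $Z(I)$ converges in law to a Poisson variable of mean $|I|$, for every $I$. Here and below, perturbations of the endpoints of $I$ by $o(1)$ are handled by comparison with slightly larger and slightly smaller sets.

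\textbf{Step 1. Truncation.} Fix a small $\epsilon>0$. We keep only the eigenvalues $\mu_n+B(s)$ with
\[
B(s)\le(1-\epsilon)T\qquad\text{and}\qquad|\cos\varphi(n)|\le1-\epsilon .
\]
Each eigenvalue within $O(1)$ of the block lies in the random window with probability $\ll1/(JT)$. Each $s$ gives $O(J)$ such eigenvalues, and $O(\epsilon T)$ of the relevant $s$ fail the first condition. For each of the other $O(T)$ values of $s$, Lemma~\ref{lem:phases} with $r=1$ shows that $O(\sqrt\epsilon J)$ eigenvalues fail the second condition. So for large $T$ the truncation changes $Z(I)$ with probability $O(\sqrt\epsilon)$.

For a given $s$ with $B(s)\le(1-\epsilon)T$, only the index $n=n_s+j$ can produce an eigenvalue in the window. By Lemma~\ref{lem:osc} and the choice of $J$,
\[
\mu_{n_s+j}+B(s)-(t+2j)=\delta_s+A(n_s)\cos\varphi(n_s+j)+o(1/T).
\]
We may therefore work with
\[
Z'=\sum_{s\in\N^2,\ B(s)\le(1-\epsilon)T}f_s\big(\varphi(n_s+j)\big),
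\]
where $f_s$ is the indicator function of the set of $\varphi$ such that
\[
|\cos\varphi|\le1-\epsilon\qquad\text{and}\qquad\delta_s+A(n_s)\cos\varphi\in I/\rho .
\]
This set is a union of $O(1)$ arcs, and it is empty unless $|\delta_s|\ll_\epsilon L/T$. By Lemma~\ref{lem:lln}, with probability tending to one only $O_\epsilon(L)$ of the functions $f_s$ are nonzero.

\textbf{Step 2. The intensity.} Let $p_s$ be the mean of $f_s$ over the circle. By Lemma~\ref{lem:osc},
\[
|A(n_s)|=(1+o(1))\,a_s\frac LT,\qquad a_s=\frac1{2(1-B(s)/T)}.
\]
Let $h(u)=\pi^{-1}(1-u^2)^{-1/2}\mathbf 1_{|u|\le1-\epsilon}$ be the truncated density of $\cos\varphi$, and let $u_s=T\delta_s/(La_s)$. Then $p_s\ll_\epsilon1/L$, and
\[
Lp_s=\frac{2|I|}{c_0a_s}\,h(u_s)+o(1)
\]
uniformly for $u_s$ outside any fixed neighborhood of $\pm(1-\epsilon)$. Lemma~\ref{lem:lln} now gives, in probability,
\[
\sum_sp_s\longrightarrow\beta_\epsilon:=|I|(1-\epsilon)\int h .
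\]
Note that $\beta_\epsilon\to|I|$ as $\epsilon\to0$.

\textbf{Step 3. Factorial moments.} Fix $r\ge1$, and take $\tau$ from Lemma~\ref{lem:phases}. By Lemma~\ref{lem:apart}, with probability tending to one the indices $n_s$ with $f_s\ne0$ are $T^{1-\tau}$-separated. For such $t$, Lemma~\ref{lem:phases} gives
\[
\frac1J\sum_{j=0}^{J-1}Z'(Z'-1)\cdots(Z'-r+1)
=\sum_{s^{(1)},\dots,s^{(r)}\text{ distinct}}p_{s^{(1)}}\cdots p_{s^{(r)}}+O(L^rT^{-\tau}).
\]
Since $\max p_s\to0$, the right side tends to $\beta_\epsilon^r$ in probability. The Poisson law is determined by its moments. Hence the conditional law of $Z'$ given $t$ converges in probability to the Poisson law of mean $\beta_\epsilon$, and so the unconditional law converges to it as well. Letting $\epsilon\to0$ proves the first assertion of the theorem.

\textbf{Step 4. Gaps.} Take $I=[0,s]$ and consider the probability that the window is empty. Since $\xi_N\sim N$, the first assertion gives
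\[
\frac1N\sum_{i\le N}\max(\xi_{i+1}-\xi_i-s,\,0)\longrightarrow e^{-s}\qquad(s>0).
\]
The functions on the left are convex in $s$ and the limit is differentiable, so their right derivatives converge to $-e^{-s}$. This is the second assertion.\qed

\begin{thebibliography}{KMW26}

\bibitem[ABR]{ABR} C.~Aistleitner, V.~Blomer, and M.~Radziwi\l\l, \emph{Triple correlation and long gaps in the spectrum of flat tori}, arXiv:1809.07881.

\bibitem[BT77]{BT77} M.~V. Berry and M.~Tabor, \emph{Level clustering in the regular spectrum}, Proc. Roy. Soc. London A \textbf{356} (1977), 375--394.

\bibitem[CKK04]{CKK04} D.~Chelkak, P.~Kargaev, and E.~Korotyaev, \emph{Inverse problem for harmonic oscillator perturbed by potential, characterization}, Comm. Math. Phys. \textbf{249} (2004).

\bibitem[Dob56]{Dob56} R.~L. Dobrushin, \emph{On Poisson's law for the distribution of particles in space}, Ukrain. Mat. Zh. \textbf{8} (1956).

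\bibitem[EMM98]{EMM98} A.~Eskin, G.~Margulis, and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. \textbf{147} (1998), 93--141.

\bibitem[EMM05]{EMM05} A.~Eskin, G.~Margulis, and S.~Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. \textbf{161} (2005), 679--725.

\bibitem[HB10]{HB10} D.~R. Heath-Brown, \emph{Pair correlation for fractional parts of $\alpha n^2$}, Math. Proc. Cambridge Philos. Soc. \textbf{148} (2010), 385--407.

\bibitem[Kim24]{Kim24} W.~Kim, \emph{Moments of Margulis functions and indefinite ternary quadratic forms}, arXiv preprint (2024).

\bibitem[KMW26]{KMW26} W.~Kim, J.~Marklof, and M.~Welsh, \emph{Values of ternary quadratic forms at integers and the Berry--Tabor conjecture for $3$-tori}, arXiv:2601.03209.

\bibitem[LMW23]{LMW23} E.~Lindenstrauss, A.~Mohammadi, and Z.~Wang, \emph{Quantitative equidistribution and the local statistics of the spectrum of a flat torus}, arXiv:2305.18261.

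\bibitem[Lut26]{Lut26} C.~Lutsko, \emph{Poissonian pair correlations for the three-particle Sutherland model}, arXiv:2609.03112.

\bibitem[LRT26]{LRT26} C.~Lutsko, N.~Rome, and N.~Technau, \emph{Poissonian correlations of $\alpha n^d$ mod $1$}, arXiv:2605.06974.

\bibitem[LT]{LT} C.~Lutsko and N.~Technau, \emph{Full Poissonian local statistics of slowly growing sequences}, Compos. Math. \textbf{161} (2025).

\bibitem[Maj92]{Maj92} P.~Major, \emph{Poisson law for the number of lattice points in a random strip with finite area}, Probab. Theory Related Fields \textbf{92} (1992), 423--464.

\bibitem[MM11]{MM11} G.~Margulis and A.~Mohammadi, \emph{Quantitative version of the Oppenheim conjecture for inhomogeneous quadratic forms}, Duke Math. J. \textbf{158} (2011), 121--160.

\bibitem[Mar02]{Mar02} J.~Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms II}, Duke Math. J. \textbf{115} (2002), 409--434.

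\bibitem[Mar03]{Mar03} J.~Marklof, \emph{Pair correlation densities of inhomogeneous quadratic forms}, Ann. of Math. \textbf{158} (2003), 419--471.

\bibitem[Sar97]{Sar97} P.~Sarnak, \emph{Values at integers of binary quadratic forms}, Harmonic analysis and number theory (Montreal, 1996), CMS Conf. Proc. \textbf{21} (1997), 181--203.

\bibitem[Sch68]{Sch68} W.~M. Schmidt, \emph{Asymptotic formulae for point lattices of bounded determinant and subspaces of bounded height}, Duke Math. J. \textbf{35} (1968), 327--339.

\bibitem[Sch70]{Sch70} W.~M. Schmidt, \emph{Simultaneous approximation to algebraic numbers by rationals}, Acta Math. \textbf{125} (1970), 189--201.

\bibitem[Sin91]{Sin91} Ya.~G. Sinai, \emph{Poisson distribution in a geometric problem}, Adv. Soviet Math. \textbf{3} (1991), 199--214.

\bibitem[Van00]{Van00} J.~M. VanderKam, \emph{Correlations of eigenvalues on multi-dimensional flat tori}, Comm. Math. Phys. \textbf{210} (2000), 203--223.

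\end{thebibliography}

\end{document}
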